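\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{property}{Property}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\title{Complete holomorphic vector fields on $\C^2$ have at most one
isolated zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a complete holomorphic vector field on $\C^2$ has at most
one isolated zero. This was known when the underlying foliation is
polynomial. We also prove that if the zero is an irrational saddle, then
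the foliation is linearizable there, without any arithmetic condition.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $X\not\equiv0$ be a holomorphic vector field on $\C^2$, with zero set
$\Sing X$. It is \emph{complete} if its flow $\ph_t$ is defined for all
$t\in\C$. Since $\C^2$ contains no compact curve, the group of periods of
a nonconstant trajectory is then trivial or infinite cyclic. The
trajectory is accordingly of \emph{type $\C$} or of \emph{type $\C^*$}.

\subsection{Suzuki's classification}
By Suzuki's work \cite{S1,S2,S3}, the closure of a trajectory of type
$\C^*$ is an analytic curve. If such trajectories fill a nonempty open set,
then $X$ has a meromorphic first integral, and a holomorphic automorphism
takes it to one of the following forms:
\begin{enumerate}
\item[1)] $(a(x)y+b(x))\,\partial_y$;
\item[2)] $\lambda x\,\partial_x+\mu y\,\partial_y$;
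\item[3)] $\lambda x\,\partial_x+(\lambda my+x^m)\,\partial_y$;
\item[4)] $f(x^my^n)\,(nx\,\partial_x-my\,\partial_y)$;
\item[5)] $x^{-l}f\big(x^m(x^ly+P)^n\big)
 \{nx^{l+1}\partial_x-[(m+nl)x^ly+mP+nxP']\,\partial_y\}$.
\end{enumerate}
Here $a,b,f$ are entire and $P(x)$ is a polynomial with $P(0)\ne0$. In 5),
$f$ vanishes at $0$ to order at least $l/m$. We say that $X$ is \emph{in
Suzuki's list} if it is conjugate to one of these fields. None of them has
an isolated zero away from the origin.

\subsection{Isolated zeros}
Bustinduy \cite{Bu1} proved that a complete polynomial field on $\C^2$ has
at most one isolated zero. This can also be read off from Brunella's
classification \cite{Br}. In \cite{Bu2} he showed that a complete
transcendental multiple of a polynomial field is in Suzuki's list, so the
bound holds whenever the foliation is polynomial.

Much less is known without an algebraic hypothesis. The germs that can
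occur were studied by Rebelo \cite{R1,R2} and Ghys--Rebelo \cite{GR}. Ito,
Sc\'ardua and Yamagishi \cite{ISY} obtained a global description, on Stein
surfaces with $H^2(\cdot,\Z)=0$, of fields with finitely many zeros one of
which is dicritical and non-nilpotent. To our knowledge, the question
whether a complete holomorphic field on $\C^2$ can have two isolated zeros
has remained open. The main obstacle is a saddle with irrational quotient
of eigenvalues, whose holonomy could a priori be a Cremer germ.

\subsection{Statement of the theorem}
\begin{theorem}\label{main}
A complete holomorphic vector field on $\C^2$ has at most one isolated
zero.
\end{theorem}

A version that also describes the zero is given in \S6.

\subsection{About the theorem and its proof}
In \cite{Bu2} the foliation is studied together with
its \emph{form of times}. There, completeness and Picard's theorem restrict
the times along an adapted fibration so strongly that a first integral
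appears. We have no fibration, and we consider instead the time needed to
go from one transversal to another. This function omits values, and the
resulting normality takes the place of algebraicity.

Let $\alpha$ be the quotient of the eigenvalues at an isolated zero. If
$\alpha$ is not a negative real number, we show that the basin of the zero
is $\C^2$ (\S3). If $\alpha<0$, we show that the holonomy of a separatrix
is linearizable (\S4). For irrational $\alpha$ this gives an invariant
plurisubharmonic function near the separatrices, which we extend in \S5.
Two such functions lead to a contradiction (\S6).

Several techniques are borrowed. In \S4 we use Fatou coordinates as in
\cite{Sh} and the Wiman--Valiron method \cite{Ha}. The configuration
excluded there is suggested by P\'erez-Marco's nonlinearizable germs
\cite{PM}. The convexity argument of Lemma~\ref{bloch} is of the kind used
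by Skoda \cite{Sk} and Demailly \cite{De}. Potential theory on a space of
leaves, used in \S6, goes back to Nishino and Suzuki (see \cite{S3}).

\medskip\noindent\textbf{Example 1.} On the smooth affine surface
$xy=z^2-1$, the complete field $x\partial_x-y\partial_y$ has two isolated
zeros. So the theorem fails for Stein surfaces in general. We shall use
that on $\C^2$ every separatrix has a global equation.

\section{Some properties of $X$ and two lemmas}

From now on $X$ is complete and $P_0$ is an isolated zero. The letters
$C,c$ denote positive constants, and $f\lesssim g$ means $f\le Cg$.

\subsection{Properties}
If $X(P)\neq0$ and $\B$ is a ball centred at $P$, there are $\delta>0$ and
a transversal disc $D$ through $P$ such that $(\tau,s)\mapsto\ph_\tau(s)$
embeds $\{|\tau|\le\delta\}\times D$ in $\B$. We call this a \emph{flow
box}. We identify $D$ with the unit disc and $P$ with $0$, and write
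$D_r=\{|s|<r\}$.

\begin{property}\label{eig}
Both eigenvalues of $X$ at $P_0$ are nonzero.
\end{property}
\begin{proof}
The argument is that of \cite{R1}. The restriction of $X$ to the
normalization of a separatrix has a simple zero. Otherwise the
corresponding trajectory, with one point added, would carry a complete
field with a multiple zero, and would be a compact rational curve. A
separatrix exists \cite{CS}, and comparing lowest order terms in its
parametrization shows that one eigenvalue is nonzero. If the other one
vanished, $P_0$ would be a saddle-node. An isolated saddle-node zero of a
complete field has a convergent weak separatrix \cite{R2}. On that
separatrix $X$ has a multiple zero, which we have just excluded.
\end{proof}

Let $\alpha$ be the quotient of the eigenvalues.

\begin{property}\label{sep}
If $\alpha\notin\R_{>0}$, the two smooth separatrices at $P_0$ extend to
closed smooth curves isomorphic to $\C$, which meet only at $P_0$.
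\end{property}
\begin{proof}
Each punctured separatrix lies in a trajectory of type $\C^*$. Its closure
is a noncompact irreducible curve, so it is obtained by adding only the
point $P_0$.
\end{proof}

\subsection{Two lemmas}
\begin{lemma}\label{comp}
Let $U,U'$ be discs and let $R_n\subset U\times U'\times\C$ be closed
analytic curves, with coordinates $(w,w',t)$. Suppose that $|t|\ge c$ on
$R_n$. Suppose also that $|t_1-t_2|\ge c$ for any two distinct points of
$R_n$ with the same $w$ or the same $w'$. Then a subsequence converges, on
compact sets, to a closed analytic curve (possibly empty).
\end{lemma}
\begin{proof}
The sum of $|t|^{-3}$ over a fibre of $w$ or of $w'$ is uniformly bounded.
Hence $\int_{R_n}|t|^{-3}(|dw|^2+|dw'|^2)\le C$. Let $\chi(w,w')\geq0$ be a
cutoff function and put $h=(|t|^{-3}-N^{-3})_+$, which is subharmonic on
$R_n$. Then
\[
\int_{R_n\cap\{|t|<N\}}\chi\,|t|^{-5}|dt|^2\lesssim\int_{R_n}\chi\,dd^ch
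=\int_{R_n}h\,dd^c\chi\le C .
\]
So the areas are locally bounded, and Bishop's theorem \cite{Bi} applies.
\end{proof}

\begin{lemma}\label{diff}
\emph{(a)} Let $N\ge1$ and let $k$ be holomorphic on $|u|<10N$ with
$|k|\le\kappa$. There is a holomorphic function $a$ on $|u|<2N$ with
$a(u+1)-a(u)=k(u)$ and $|a'|\le C\kappa$, where $C$ is universal.

\emph{(b)} Let $G(w)=w+\eps(\xi(w)+o(1))$ be a sequence of holomorphic maps
near a point where $\xi\neq0$, with $\eps\to0^+$. On a fixed neighbourhood
of this point there are coordinates $u$ with $u\circ G=u+1$ and
$\eps\xi u'\to1$.
\end{lemma}
\begin{proof}
(a) For $0<\Re u<1$ put
$a(u)=\frac1{2i}\int_{-4Ni}^{4Ni}k(v)\cot\pi(v-u)\,dv$. By the jump formula
for Cauchy integrals, $a$ continues to $|\Re u|,|\Im u|<3N$ as a solution
of the equation, and $|a|\lesssim\kappa N$ there. Now apply Cauchy's
estimate.

(b) This is the usual construction of Fatou coordinates \cite{Sh}. In the
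variable $v=\eps^{-1}\int dw/\xi$ we have $G=v+1+o(1)$ and $G'=1+o(\eps)$
on a disc of radius $c/\eps$. Interpolate linearly between a vertical
segment and its image. This identifies the region between them, glued by
$G$, with a piece of $\C/\Z$ by a $(1+o(1))$-quasiconformal map.
Uniformizing gives $u$ with $du/dv=1+o(1)$. The functional equation extends
$u$, and the estimate persists because $(G^j)'=1+o(1)$ for
$|j|\lesssim1/\eps$.
\end{proof}

\section{$\alpha\notin\R_{<0}$}

\begin{proposition}\label{poinc}
If $\alpha\notin\R_{<0}$, then $X$ is conjugate on $\C^2$ to a field of the
form \emph{2)} or \emph{3)}.
\end{proposition}
\begin{proof}
Multiply $X$ by a constant so that both eigenvalues have positive real
part. The basin $\Omega=\{P:\ph_{-\tau}(P)\to P_0\text{ as }\tau\to+\infty\}$
is open and invariant. The Poincar\'e--Dulac coordinates extend by the flow
to a biholomorphism $(x_1,x_2):\Omega\to\C^2$, which takes $X$ to the form
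2) or 3). By the maximum principle, a holomorphic disc with boundary in
$\Omega$ lies in $\Omega$. So it is enough to show that
$\partial\Omega\subset\Sing X$.

Suppose there is a flow box at a point of $\partial\Omega$. Choose it
disjoint from the compact set $\{|x_1|,|x_2|\le1\}$, and put
$O=D\cap\Omega$. Then $0\in\partial O$, and every circle $|s|=r<1$ meets
$D\setminus O$. We shall construct Lipschitz functions $\eta_R$ on
$\overline D_{1/2}$ with the following properties: they are supported in
$O$, their Dirichlet integrals are bounded, and they equal $1$ on any given
compact subset of $O$ for large $R$.

This gives a contradiction. For rapidly increasing $R_j$ the gradients of
the $\eta_{R_j}$ have disjoint supports, so the average of $N$ of these
functions has Dirichlet integral $O(1/N)$. But this average equals $1$ on a
fixed small disc, and it vanishes somewhere on each circle $|s|=r$. Its
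Dirichlet integral is therefore bounded below.

Fix a cutoff function $\chi$ on $D$ with $\chi=1$ on $D_{1/2}$. Put
$r_j=\log|x_j|$ and $\omega=d\log x_1\wedge d\log x_2$.

\smallskip\noindent\textbf{1.} \emph{$\alpha\notin\R$.}
By Property~\ref{sep} we may assume that the box avoids $x_1x_2=0$. On $O$
the map $r=(r_1,r_2)$ avoids the negative quadrant, and $|r|\to\infty$ at
$D\cap\partial O$. In the box, $\omega=d\tau\wedge\theta$, where
$\theta=\lambda_1d\log x_2-\lambda_2d\log x_1$ and $\lambda_1,\lambda_2$
are the eigenvalues. The box is embedded, and $\{|r|\le R\}$ has
$|\omega|^2$-volume $O(R^2)$. Hence
$\int_{O\cap\{|r|\le2R\}}|\theta|^2\lesssim R^2$.

Write $d\log x_j=a_j\,ds$ on $O$. Since
$|\Re(\lambda_1\bar\lambda_2)|<|\lambda_1\lambda_2|$, the expression
$|\lambda_1a_2-\lambda_2a_1|^2$ is a positive definite form in $(a_1,a_2)$
plus a real multiple of $\Im(a_2\bar a_1)$. Thus
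\[
|\nabla r|^2\,dA\le C|\theta|^2+C'\,dr_1\wedge dr_2
\]
for some $C'\in\R$. Let $\eta(r)=\min(1,(2-|r|/R)_+)$. There is a
$1$-form $\beta$ on $\R^2$ with $|\beta|\lesssim R\eta$ and
$d\beta=\eta^2dr_1\wedge dr_2$ outside the negative quadrant. To obtain it,
subtract from $\eta^2$ a bump of the same integral supported in the
quadrant, integrate radially from infinity, and use scaling in $R$. By
Stokes' theorem, $I=\int\chi^2\eta^2|\nabla r|^2$ satisfies
$I\lesssim R^2+RI^{1/2}$. So $I\lesssim R^2$, and we take
$\eta_R=\eta(2r)$.

\smallskip\noindent\textbf{2.} \emph{$\alpha>0$.}
We may assume that $X=x_1\partial_1+(\alpha x_2+ex_1^\alpha)\partial_2$
with $\alpha\ge1$, where $e=0$ unless $\alpha$ is an integer. Put
$b=r_2/\alpha-r_1$ and $N=\max(r_1,r_2/\alpha)$. Then $N>0$ on $O$, and
$N\to\infty$ at $D\cap\partial O$. Choose a smooth convex function $h$ with
$h=0$ on $(-\infty,1]$ and $h'=1$ on $[2,\infty)$, and put
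\[
U=r_1+R\,h(b/R),\qquad\psi=(5R-U)_+ .
\]
The function $U$ is smooth on $O$ and $N-2R\le U\le N$, so
$0\le\psi\le7R$. Moreover $\Delta U=R^{-1}h''(b/R)|\nabla b|^2$ is
supported in $\{R\le b\le2R\}$.

On that set $X\log x_1=1$ and $X\log x_2=\alpha+O(e^{-R})$. The maps
$\ph_\tau$, $|\tau|\le\delta$, have Jacobian $1+O(e^{-R})$ there with
respect to $\omega$. Also $|\nabla r_1|\le|\nabla U|+|\nabla b|$. For large
$R$ we get
\[
|\nabla b|^2\lesssim|\omega(X,\partial_s)|^2+e^{-2R}|\nabla U|^2 .
\]
On $\{R\le b\le2R,\ \psi>0\}$ we have $|r_1|\le5R$. As in the first case,
the integral of $|\omega(X,\partial_s)|^2$ over this set is therefore
$O(R^2)$. Integration by parts gives
\[
\int\chi^2|\nabla\psi|^2\le2\int\chi^2\psi\,\Delta U+4\int\psi^2|\nabla\chi|^2
\lesssim R^2+e^{-2R}\int\chi^2|\nabla\psi|^2 .
\]
So $\int\chi^2|\nabla\psi|^2\lesssim R^2$, and we take
$\eta_R=\min(1,\psi/R)$.
\end{proof}

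\section{$\alpha\in\R_{<0}$}

\subsection{Logarithmic coordinates}
Multiply $X$ by a constant so that the eigenvalues are $1$ and $\alpha$.
Let $C_1,C_2$ be the corresponding closed separatrices. Choose entire
reduced equations $y$ of $C_1$ and $x$ of $C_2$, so that $Xx=g_1x$ and
$Xy=g_2y$ with $g_1,g_2$ entire. After multiplying $x$ by a unit, its
restriction to $C_1$ is a coordinate in which $X=x\partial_x$. Then $g_1=1$
on $C_1$, and $g_2(P_0)=\alpha$.

Let $\widetilde M$ be the covering of $\C^2\setminus(C_1\cup C_2)$ on which
$\ell=\log x$ and $\zeta=\frac1{2\pi i}\log y$ are single valued. The flow
lifts to $\widetilde M$. For $(k,l)\in\Z^2$ let $\gamma_{k,l}$ be the deck
transformation that adds $2\pi ik$ to $\ell$ and $l$ to $\zeta$.

Write $H_h=\{\Im z>h\}$. Take a flow box over a small disc in $\{x=1\}$
centred on $C_1$. For large $h$, the punctured disc lifts to a map
$\sigma:H_h\to\widetilde M$ with $\ell\circ\sigma=0$ and
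$\zeta\circ\sigma(z)=z$. Note that $\sigma(z+1)=\gamma_{0,1}\sigma(z)$. The
holonomy $F$ and the return time $T$ along the circle $|x|=1$ of $C_1$ are
defined by
\[
\ph_{T(z)}\sigma(z)=\gamma_{1,0}\,\sigma(F(z)).
\]
The functions $F-\id$ and $T$ are holomorphic in $e^{2\pi iz}$. Their
values at $i\infty$ are $\alpha$ and $2\pi i$, the first because the mean
of $g_2$ on that circle is $g_2(P_0)$. Put $T_j=\sum_{0\le i<j}T\circ F^i$,
extended to $j<0$ by the rule $T_{i+j}=T_i+T_j\circ F^i$.

\subsection{An impossible configuration}
We consider sequences, and omit the index. Given a sequence of positive
integers $q$, a quantity is \emph{negligible} if it is $o(q^{-N})$ for
every $N\geq0$.

\begin{proposition}\label{expo}
There is no sequence of data $p\in\Z$, $q\ge1$, $\nu\ge1$, $\eps>0$, $h$,
$z_*$, with $|q\alpha-p|\le1$, $h\to\infty$ and $\nu(\Im z_*-h)\to\infty$,
such that:
\begin{enumerate}
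\item[(i)] for $0\le j\le q$, $F^j$ is defined on $H_h$ and
$(F^j)'=1+o(1)$ uniformly;
\item[(ii)] in the coordinate $w=\nu(z-z_*)$, the map $G=F^q-p$ satisfies
$G(w)=w+\eps(e^{iw}+o(1))$, locally uniformly on $\C$;
\item[(iii)] $\eps$ is negligible, and so is $T_q-2\pi iq$, locally
uniformly in $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose there is one. By (i) and Schwarz's lemma in the variable
$e^{2\pi iz}$, we have $F^j(z)=z+j\alpha+o(1)$. Put $\gamma=\gamma_{q,p}$,
so that $\ph_{T_q(w)}\sigma(w)=\gamma\sigma(Gw)$. A \emph{return of order
$k$} is a triple $(w,w',t)$ with
\[
\ph_t\sigma(w)=\gamma^k\sigma(w').
\]
The returns of order $k$ form a closed analytic curve, which is locally a
graph over $w$ and over $w'$. It is preserved by
\begin{equation}\label{GG}
(w,w',t)\mapsto(Gw,\ Gw',\ t-T_q(w)+T_q(w')).
\end{equation}
Every return other than $(w,w,0)$ has $|t|>\delta$. Two distinct returns of
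the same order that share $w$, or share $w'$, differ by a nontrivial return
of order $0$.

\smallskip\noindent\emph{Step 1: two averages.}
The function $Z=\zeta-\frac pq\frac{\ell}{2\pi i}$ is invariant under
$\gamma$. For $z\in H_h$ put
\[
\bar Z(z)=\frac1{T_q}\int_0^{T_q}Z(\ph_\tau\sigma(z))\,d\tau,\qquad
\bar\ell(z)=\frac1{T_q}\int_0^{T_q}\big(\ell(\ph_\tau\sigma(z))-\tau\big)d\tau .
\]
We integrate along the polygon $\Pi(z)$ with vertices
$T_0(z),\dots,T_q(z)$. At time $T_j(z)+\tau$, with $\tau$ bounded, the
point is $\gamma_{j,0}\ph_\tau\sigma(F^jz)$. There
\[
Z=F^jz-jp/q+e(\tau,F^jz),\qquad \ell=2\pi ij+e_1(\tau,F^jz),
\]
where $e(\tau,z)$ and $e_1(\tau,z)$ are holomorphic in $\tau$ and
$e^{2\pi iz}$, and bounded with their derivatives. So near the polygon the
derivatives of $Z$ and $\ell$ in $\tau$ and $z$ are $O(q)$. Also
$T_q\cdot(\bar Z-z)$ is a sum of $q$ bounded terms whose derivatives are
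$o(1)$, while $T_q=2\pi iq(1+o(1))$ and $T_q'=o(q)$. Hence
\begin{equation}\label{bars}
\bar Z'=1+o(1),\qquad\bar\ell'=O(q)\qquad\text{on }H_h .
\end{equation}

\smallskip\noindent\emph{Step 2: short returns.}
Fix $R$, and fix $c_0>0$ so small that the iterates $G^k$,
$|k|\le c_0/\eps$, are defined on $|w|\le R+2$. Call the returns
$(w,G^kw,T_{kq}(w))$ with $|k|\le c_0/\eps$ \emph{local}. For each order
they form a union of components of the curve of returns. We claim:
\begin{quote}
$(*)$\ \ There is $c\in(0,1)$ such that, far enough in the sequence, every
return with $|w|,|w'|\le R$ and $|t|\le cq/\eps$ is local.
\end{quote}

Suppose not. Along a subsequence there are nonlocal returns with
$|w|,|w'|\le R$ and $t=o(q/\eps)$. Put $d=R+1-\max(|w|,|w'|)$. Among all
nonlocal returns with $d>0$, choose one that maximizes $d^2/|t|$ up to a
factor $2$. Let $k$ be its order, $m=|t|$ and $\rho=d/2$. Then
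\begin{equation}\label{mrho}
\delta<m=o(\rho^2q/\eps),\qquad\text{and in particular}\quad\rho/\eps\to\infty .
\end{equation}
Nonlocal returns between points of the two discs of radius $\rho$ about $w$
and $w'$ have time at least $m/8$ in modulus. Rescale these discs by $\rho$
and time by $m$. Lemma~\ref{comp} then applies to the nonlocal returns of
order $k$.

The limit curve has a point with $|t|=1$, and it contains no line on which
both $w$ and $w'$ are constant. After possibly exchanging $w$ and $w'$, it
is a graph over $w$ near some point with $|t|<2$. In a small neighbourhood
of that point the approximating curves have only one sheet, because their
sheets are separated. We obtain a graph $(w,\iota(w),t(w))$ of nonlocal
returns over a disc of radius $c\rho$, with $|t|\le2m$ and
$|\iota'|\lesssim1$. Let $w_1$ be its centre, $w_1'=\iota(w_1)$ and
$t_1=t(w_1)$.

The map \eqref{GG} is $o(1)$-close to the identity in the rescaled
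variables. So it preserves this graph over a smaller disc, and
$t(Gw)-t(w)$ is negligible there. Since $|t''|\lesssim m/\rho^2$, Taylor's
formula and \eqref{mrho} show that $\eps t'$ is negligible. Thus
\begin{equation}\label{flat}
t(w)-t_1\ \text{ and }\ \iota(w)-w_1'\ \text{ are negligible when }w-w_1=O(\eps).
\end{equation}

By Lemma~\ref{diff}, on a disc of fixed radius about $w_1$ there are a
coordinate $u$ with $u\circ G=u+1$ and a function $A$ with
$A\circ G-A=T_q$, such that $dA/du-2\pi iq$ is negligible. Normalize $A$ by
$A(w_1)=-t_1$. Since $t_1=o(q/\eps)$, the function $A$ has a zero $w_0$
with $w_0-w_1\to0$. Put $u_j=u(w_j)$ and
\[
J(w)=\ph_{-A(w)}\sigma(w).
\]
Then $J\circ G=\gamma^{-1}J$. So $Z\circ J$ and $\ell\circ J+2\pi iq\,u$
are $1$-periodic holomorphic functions of $u$. By Cauchy's theorem, the
mean of either one along a path from $u$ to $u-1$ does not depend on the
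path or on its starting point. We compute these means in two ways, up to
negligible errors.

Near $w_0$ we have $J(w)=\ph_\tau\sigma(w)$ with
$\tau\approx-2\pi iq(u-u_0)$. Take the path on which $\tau$ follows
$\Pi(w_0)$. It stays within $O(\eps)$ of $w_0$. By Step 1 the two means are
\[
\bar Z(w_0)\quad\text{and}\quad\bar\ell(w_0)+2\pi iq\,u_0 .
\]
Near $w_1$ we have $J(w)=\gamma^k\ph_\tau\sigma(\iota(w))$, where
$\tau=-A(w)-t(w)\approx-2\pi iq(u-u_1)$ by \eqref{flat}. Take the path on
which $\tau$ follows $\Pi(w_1')$. The two means are
\[
\bar Z(w_1')\quad\text{and}\quad\bar\ell(w_1')+2\pi iq\,(u_1+k).
\]
By \eqref{bars}, the distance between $w_0$ and $w_1'$ in the coordinate
$z$ is negligible. Hence so is $\bar\ell(w_0)-\bar\ell(w_1')$, and
therefore so is $u_0-u_1-k$. It follows that $k=o(1/\eps)$, and that
$t_1=A(w_0)-A(w_1)$ differs negligibly from
$A(G^kw_1)-A(w_1)=T_{kq}(w_1)$. So $\sigma(G^kw_1)$ flows to $\sigma(w_1')$
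in negligible time. This time must be $0$, and the return
$(w_1,w_1',t_1)$ is local. This contradiction proves $(*)$.

\smallskip\noindent\emph{Step 3: conclusion.}
Consider the returns of order $k=\lfloor1/\eps\rfloor$, with time
coordinate $\eps t/(2\pi iq)$. A local return of this order would have time
coordinate close to $1$. So, by $(*)$, Lemma~\ref{comp} applies on every
bidisc, and a subsequence converges to a closed curve in $\C^3$.

Near a point with $\Im w$ large, $G^k$ converges to the time one map of
$e^{iw}\partial_w$. The limit curve therefore contains an open piece of
\[
\Gamma=\{e^{-iw'}=e^{-iw}-i\}\times\{1\}.
\]
The curve $\Gamma$ is the universal abelian covering of
$\C\setminus\{0,i\}$, so it is irreducible and lies entirely in the limit.
Over a generic $w$ it contains two points $(w,w',1)$ and $(w,w'+2\pi,1)$.
Approximating them over the same $w$, we obtain returns of order $0$ and
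time $o(q/\eps)$ between points close to $w'$ and to $w'+2\pi$. By $(*)$
these returns are local, hence trivial. This is absurd.
\end{proof}

\subsection{Linearization}
\begin{proposition}\label{lin}
If $\alpha=p/q$ is rational, then $F^q=\id+p$ and $X$ is in Suzuki's list.
If $\alpha$ is irrational, the holonomy is linearizable.
\end{proposition}
\begin{proof}
\textbf{1.} \emph{$\alpha=p/q$.} If $F^q\neq\id+p$, then
$F^q(z)-p-z=ae^{2\pi iNz}(1+o(1))$ at $i\infty$, with $a\ne0$ and $N\ge1$.
Take $\nu=2\pi N$, $h\to\infty$, and $z_*\in H_{2h}$ with
$ae^{2\pi iNz_*}>0$. These data contradict Proposition~\ref{expo}. So
$F^q=\id+p$, and the trajectories of type $\C^*$ fill an open set.

\smallskip\noindent\textbf{2.} \emph{$\alpha\notin\Q$.} Let $p_n/q_n$ be
the convergents of $\alpha$ and $\beta_n=q_n\alpha-p_n$. Recall that
$|\beta_n|<1/q_{n+1}$, that $\dist(k\alpha,\Z)>1/(2q_n)$ for $0<k<q_n$, and
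that $q_n$ grows at least exponentially. We write $p,q,\beta$ for
$p_n,q_n,\beta_n$.

There are weights $a_j$, $0\le j\le20q$, with $\sum|a_j|\le2$, such that
$\sum_ja_je^{2\pi ijk\alpha}$ equals $1$ for $k=0$ and $0$ for $0<k<q$.
Indeed, let $K(x)=\big(\frac1{10q}\sum_{0\le j<10q}e^{2\pi ijx}\big)^2$.
The matrix $K((k-k')\alpha)$, $0\le k,k'<q$, has diagonal entries $1$, and
its off-diagonal column sums are less than $1/2$ in absolute value. So a
combination of the functions $K(x-k'\alpha)$ does the job. Since the
holonomy is formally linearizable, every holomorphic function $f$ of
$e^{2\pi iz}$ satisfies
\begin{equation}\label{avg}
\sum_ja_j\,f\circ F^j=f(i\infty)+O(e^{2\pi iqz}).
\end{equation}

Let $\mathcal P(n,h,\kappa)$ be the following statement: for
$0\le j\le21q_n$, the map $F^j$ is defined on $H_h$ and
$|(F^j)'-1|\le\kappa$ there. It implies $|F^j(z)-z-j\alpha|\le\kappa$.
Assume it holds with $n,h$ large and $\kappa$ small. Put
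\[
\eta=q^{-1/4},\quad G=F^q-p,\quad\theta=G-\id,\quad
r=\sum_ja_j\,\theta\circ F^j-\beta .
\]
The function $r$ is bounded on $H_h$, because
$\theta\circ F^j=F^{q+j}-F^j-p$. By \eqref{avg} and Schwarz's lemma,
$|r|\lesssim e^{-2\pi q(\Im z-h)}$.

If $z$ and $Gz$ lie in $H_h$, then
$\theta(F^jz)=F^j(Gz)-F^j(z)=\theta(z)(1+O(\kappa))$, and so
\begin{equation}\label{theta}
\theta=(\beta+r)(1+O(\kappa)).
\end{equation}
On $H_{h+\eta}$ the right side is much smaller than $\eta$. By continuity
from $i\infty$, \eqref{theta} holds on all of $H_{h+\eta}$. Now apply
\eqref{avg} to $T_q$. Since $T_q\circ F^j=O(q)$ on $H_h$ and
$T_q\circ F^j-T_q=T_j\circ G-T_j=O(q|\theta|)$, we get
\begin{equation}\label{Tq}
T_q-2\pi iq=O\big(q|\theta|+qe^{-2\pi q^{3/4}}\big)\quad\text{on }H_{h+\eta}.
\end{equation}

Let $M(b)$ be the maximum of $|r|$ on $\Im z=b$. Call the step \emph{good}
if $M(h+3\eta)\le q^{1/2}|\beta|$. In that case
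$|\theta|\lesssim q^{1/2}/q_{n+1}$ on $H_{h+3\eta}$. For
$k\le21q_{n+1}/q$, the map $G^k$ then moves the points of $H_{h+5\eta}$ by
$O(q^{-1/2})$, and Cauchy's estimate gives $(G^k)'=1+O(\eta)$ there. Since
$F^{kq+j}=F^j\circ G^k+kp$, we obtain
$\mathcal P(n+1,h+5\eta,\kappa+C\eta)$.

For any $n_0$, the statement $\mathcal P(n_0,h,1/n_0)$ holds for some
$h\geq n_0$. Suppose that, for some large $n_0$, all the following steps
are good. Since $\sum q_n^{-1/4}<\infty$, the iterates of the holonomy are
then uniformly bounded near its fixed point, and it is linearizable.

Otherwise take the first bad step for each $n_0$. This gives a sequence of
bad steps with $q\to\infty$, $h\to\infty$ and $\kappa\to0$. The function
$\log M$ is convex. Let $-\nu(b)$ be its right derivative; then $\nu$ is
nonincreasing and $\nu\ge2\pi q$. Put $L=q^{1/8}$, $b_0=h+2\eta$ and
$b_{i+1}=b_i-2L/\nu(b_i)$. Continue as long as
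$\nu(b_{i+1})>(1+1/L)\nu(b_i)$. The total displacement is
$O(L^2/q)=o(\eta)$, so the process stops.

Let $b$ be the midpoint of the last interval, and $\nu=\nu(b)$. Then
$M(b+s/\nu)=M(b)e^{-s+o(1)}$ for bounded $s$. Choose $z_*$ with
$\Im z_*=b$ and $|r(z_*)|=M(b)$. The functions
$e^{-iw}r(z_*+w/\nu)/r(z_*)$ equal $1$ at $0$ and are bounded by $1+o(1)$
on compact sets. So they tend to $1$. Since the step is bad,
$\beta=o(M(b))$, and \eqref{theta} gives
\[
G(w)=w+\nu r(z_*)(e^{iw}+o(1)).
\]
A real translation of $z_*$ by $O(1/\nu)$ makes the coefficient equal to
$\eps=\nu M(b)>0$. We have $M(b)\lesssim e^{-2\pi q^{3/4}}$, and convexity
gives $\nu\lesssim\eta^{-1}\log(1/M(b))$. So $\eps$ is negligible, and by
\eqref{Tq} so is $T_q-2\pi iq$. This contradicts Proposition~\ref{expo}.
\end{proof}

\section{$\alpha\in\R_{<0}\setminus\Q$}

In this section we assume that $X$ is not in Suzuki's list. Thus no open
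set consists of trajectories of type $\C^*$. We reparametrize $\sigma$ by
the linearizing coordinate and translate it, so that
\[
F(z)=z+\alpha\quad\text{and}\quad|T-2\pi i|\le1\quad\text{on }H=H_0 .
\]
We still have $\ell\circ\sigma=0$ and $\sigma(z+1)=\gamma_{0,1}\sigma(z)$.
Put $\Phi(t,z)=\ph_t\sigma(z)$. For $\lambda=(k,l)\in\Z^2$ put
$\eps_\lambda=k\alpha-l$. Then
\begin{equation}\label{deck}
\Phi(t+T_k(z),z)=\gamma_\lambda\Phi(t,z+\eps_\lambda).
\end{equation}
The $j$-th Fourier coefficient of $T_{q_n}$, $j\geq1$, is that of $T$ times
$(e^{2\pi ij\beta_n}-1)/(e^{2\pi ij\alpha}-1)$. This factor is $O(j)$
uniformly in $n$, and it tends to $0$ for fixed $j$. So
$T_{q_n}-2\pi iq_n\to0$ locally uniformly, and
\begin{equation}\label{rigid}
\ph_{2\pi iq_n}\Phi(t,z)=\gamma_{q_n,p_n}\Phi(t+o(1),z+\beta_n).
\end{equation}

\subsection{The rotation domain}
\begin{lemma}\label{inj}
The map $\Phi:\C\times H\to\widetilde M$ is injective.
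\end{lemma}
\begin{proof}
A relation $\ph_t\sigma(z)=\sigma(z')$ extends uniquely to a germ
$\ph_{t(z)}\sigma(z)=\sigma(\iota(z))$. Applying $\ph_{2\pi iq_n}$ and
using \eqref{rigid} gives $\iota(z+\beta_n)=\iota(z)+\beta_n$ for large
$n$. So every such germ is a translation $\iota(z)=z+e$. Given a nontrivial
relation, we may assume that $\Im e\ge0$.

Let $O$ be the open set of those $z\in H$ for which
$\ph_t\sigma(z)=\sigma(z+e)$ has a solution $t$. The solution is unique,
since two solutions would give an open set of periodic points. Hence
$e\neq0$ and $|t|>\delta$. The function $t$ is holomorphic and $1$-periodic
on $O$, and it tends to $\infty$ at $H\cap\partial O$. By Rad\'o's theorem,
$1/t$ extends to a bounded holomorphic function of $e^{2\pi iz}$ on the
unit disc.

If this function vanishes at the centre, Rouch\'e's theorem gives $z$ with
$t(z)=T_k(z)$ for some large $k$. Then $\ell(\ph_{t}\sigma(z))=2\pi ik$,
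whereas $\ell\circ\sigma=0$. So $t$ has a finite nonzero limit at
$i\infty$. But
$0=\ell(\ph_t\sigma(z))=\int_0^tg_1(\ph_\tau\sigma(z))\,d\tau$ and $g_1=1$
on $C_1$, so this limit is $0$. This is a contradiction.
\end{proof}

Let $S\subset\C^2$ be the open set covered by the image of $\Phi$. By
\eqref{deck} and Lemma~\ref{inj}, we have $S=(\C\times H)/\Z^2$, and
$\Im z$ is well defined on $S$. Define the flow invariant function
\[
v=(\Im z-1)_+\ \text{ on }S,\qquad v=0\ \text{ outside }S .
\]

\begin{proposition}\label{cont}
The function $v$ is continuous, and hence plurisubharmonic, on
$\C^2\setminus(C_1\cup C_2\cup\Sing X)$.
\end{proposition}

The proof occupies the rest of this section. We only need to consider a
point $P\notin S$. The closure $N$ of the set
$\{\ph_\tau\sigma(z):\Im z\ge1,\ \tau\in[0,T(z)]\}$ in $\C^2$ is a compact
subset of $S\cup C_1$. Take a ball $\B$ centred at $P$ and disjoint from
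$N\cup C_1\cup C_2$, and a flow box at $P$ inside $\B$. Fix a lift of $\B$
to $\widetilde M$. On the open set $O=D\cap\{v>0\}$ write
$s=\Phi(t(s),z(s))$. Then $z'\neq0$ on $O$, and $0\notin O$.

We record two facts. First, $t(s)$ does not lie on the infinite polygon
with vertices $T_k(z(s))$, $k\in\Z$, because $s\notin N$. This polygon
passes through $0$, depends continuously on $s$, and has edges within an
angle $\pi/6$ of the vertical. So on each component of $O$ there is a sign
for which $|\arg(\pm t)|<2\pi/3$. The function
\[
a=\Re(\pm t)^{1/2}
\]
is therefore positive and harmonic on $O$, and
$\frac12|t|^{1/2}\le a\le|t|^{1/2}$. Second,
\begin{equation}\label{bdry}
\text{if $s\in O$ tends to a point of $D\setminus O$ and $t(s)$ stays
bounded, then $v(s)\to0$.}
\end{equation}
Otherwise the limit point would lie in $O$ or in $C_1$.

\subsection{Two properties of $O$}
\begin{lemma}\label{simply}
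The components of $O$ are simply connected.
\end{lemma}
\begin{proof}
Let $\Delta\subset D$ be a Jordan domain with $\partial\Delta\subset O$. By
\eqref{rigid}, $\ph_{2\pi iq_n}(s)\to s$ in $\C^2$ near $\partial\Delta$.
By the maximum principle the same holds near $\overline\Delta$. Projecting
along the flow box, we get commuting holomorphic maps $G_n\to\id$ near
$\overline\Delta$. In $\widetilde M$, the trajectory of $s$ passes through
$\gamma_{q_n,p_n}G_n(s)$. Near $\partial\Delta$ we have
$z\circ G_n=z+\beta_n$. So $(G_n-\id)/\beta_n$ converges on
$\overline\Delta$ to a holomorphic function $\xi$, which equals $1/z'$ near
$\partial\Delta$.

Suppose $\xi$ has a zero. For some large $n$, the map $G_n$ then has a
nonempty finite set of fixed points in $\Delta$. For $m$ large, $G_m$
preserves this set and hence fixes it pointwise. The trajectory of such a
point has closed loops in the two independent classes $(q_n,p_n)$ and
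$(q_m,p_m)$. This is impossible, since its group of periods is cyclic.

So $\int ds/\xi$ extends $z$ to $\Delta$, and $\Im z>1$ on
$\overline\Delta$ by the minimum principle. Let $O'$ be the component of
$O\cap\Delta$ adjacent to $\partial\Delta$. By \eqref{bdry}, $t\to\infty$
at $\Delta\cap\partial O'$. By Rad\'o's theorem, $(\pm t)^{-1/2}$, extended
by zero outside $O'$, is holomorphic on $\Delta$. Its real part is
nonnegative, so it has no zero. Thus $O'=\Delta$.
\end{proof}

\begin{lemma}\label{bloch}
$|z'(s)|\dist(s,\partial O)$ is bounded on $O$.
\end{lemma}
\begin{proof}
Suppose not. By Bloch's theorem, $z$ has inverse branches $s(z)$ on discs
of radius $Y\to\infty$. We measure $z$ from the centre of such a disc. All
terms $o(1)$ below refer to $Y\to\infty$, and are uniform in the other
choices. Put $\psi(z)=t(s(z))$ and $f(\tau,z)=\ph_\tau(s(z))$. For
$\lambda=(k,l)$ put
\[
\omega_\lambda(z)=T_k(z)+\psi(z+\eps_\lambda)-\psi(z).
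\]
By \eqref{deck},
\begin{equation}\label{rel}
f(\tau+\omega_\lambda(z),z)=\gamma_\lambda f(\tau,z+\eps_\lambda),\qquad
\omega_{\lambda+\mu}(z)=\omega_\lambda(z)+\omega_\mu(z+\eps_\lambda).
\end{equation}
Since the flow box is embedded, $|\omega_\lambda|>\delta$ for
$\lambda\ne0$. Apply Harnack's inequality to
$\log(|\omega_\lambda|/\delta)$. For any fixed $L$ and bounded
$\eps_\lambda$, it gives
\begin{equation}\label{harn}
\omega_\lambda(z)=\omega_\lambda(0)(1+o(1))\qquad\text{for }
|z|\le L/|\omega_\lambda(0)| .
\end{equation}
For every basis $\lambda,\mu$ of $\Z^2$ we also have
\begin{equation}\label{period}
\int_0^{\eps_\mu}\omega_\lambda\,dz-\int_0^{\eps_\lambda}\omega_\mu\,dz=\pm2\pi i .
\end{equation}
Indeed, the terms in $\psi$ cancel. The rest does not depend on the base
point, by the cocycle relation, and can be computed at $i\infty$.

\smallskip\noindent\emph{Step 1: a reduced basis.}
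Call a basis $\lambda,\mu$ \emph{admissible} if
$|\eps_\lambda\omega_\mu(0)|\le100$ and
$|\eps_\mu\omega_\lambda(0)|\le100$. Two consecutive convergents of high
order form such a basis. Given an admissible basis, order it so that
$\Theta=\omega_\mu(0)/\omega_\lambda(0)$ has $|\Theta|\ge1$, and put
$m=|\omega_\lambda(0)|$. Then
\[
|\eps_\lambda|\le100/(m|\Theta|),\qquad|\eps_\mu|\le100/m .
\]
By \eqref{rel} and \eqref{harn},
$\omega_{k\lambda}(z)=k\omega_\lambda(0)(1+o(1))$ for $|k|\le2|\Theta|$ and
$|z|\le L/m$.

Suppose $|\Im\Theta|\le|\Theta|/3$. Let $k$ be the integer nearest to
$\Re\Theta$, and put $\mu'=\mu-k\lambda$. Then
$|\omega_{\mu'}(0)|\le0.7\,|\omega_\mu(0)|$, so
$|\eps_\lambda\omega_{\mu'}(0)|\le70$. By \eqref{harn} and \eqref{period},
$|\eps_{\mu'}\omega_\lambda(0)|\le70+2\pi+o(1)$. So $\lambda,\mu'$ is again
admissible, and $|\omega_\lambda(0)|+|\omega_\mu(0)|$ has decreased by at
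least $0.3\,\delta$. After finitely many such steps we may assume that
\[
|\Im\Theta|>|\Theta|/3 .
\]
Now take $k=\lceil|\Theta|\rceil$. The function
$\omega_\mu(z)/\omega_{k\lambda}(z+\eps_\mu)$ omits $0$ and $-1$ on
$|z|<Y/2$, and its modulus at $0$ lies in $[1/3,2]$. Schottky's theorem
gives
\begin{equation}\label{mu}
\omega_\mu(z)=\omega_\mu(0)(1+o(1))\qquad\text{for }|z|\le L/m .
\end{equation}

\smallskip\noindent\emph{Step 2: convexity.}
Let $\varrho$ be the square of the distance to $P$ in $\C^2$, and put
\[
M(R,r)=\max\{\varrho(f(\tau,z)):|\tau|\le Rm,\ |z|\le r/m\}.
\]
This is a convex function of $(\log R,\log r)$. We claim that, with
$r=5000$,
\begin{equation}\label{self}
M(4,r)\le M(2,2r).
\end{equation}

Take $L=10^5$ and use the variable $u=z/\eps_\lambda$. By
Lemma~\ref{diff}(a) there is a function $A$ on $|z|\le L/m$ with
$A(z+\eps_\lambda)-A(z)=\omega_\lambda(z)$ and
$dA/du=\omega_\lambda(0)(1+o(1))$. Given $|\tau_0|\le4m$ and
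$|z_0|\le r/m$, put
\[
\tau(z)=\tau_0+A(z_0)-A(z),\qquad J(z)=f(\tau(z),z).
\]
By \eqref{rel}, $J$ is $1$-periodic in $u$ as a map to $\C^2$. By
\eqref{mu} and Rouch\'e's theorem, the equations
$\tau(z)=\omega_{\pm20\mu}(z)$ have solutions $u_\pm$ with
\[
u_\pm-u_0=\tau_0/\omega_\lambda(0)\mp20\,\Theta+o(|\Theta|).
\]
So $\Im u_0$ lies between $\Im u_+$ and $\Im u_-$, and
$|z_\pm-z_0|\le2500/m$. On the segment $[u_\pm,u_\pm+1]$ we have, in
$\C^2$,
\[
J(z)=f\big(\tau(z)-\omega_{\pm20\mu}(z),\ z\pm20\,\eps_\mu\big).
\]
By \eqref{mu} and Cauchy's estimate, $\omega_{\pm20\mu}$ varies by $o(m)$
on this segment. So the first argument of $f$ has modulus at most $2m$, and
the second at most $2r/m$. The maximum principle for $\varrho\circ J$ on
the annulus between the two segments gives \eqref{self}.

The function $j\mapsto M(2^{2-j},2^jr)$ is convex, so by \eqref{self} it is
nondecreasing for $j\ge1$. Take the least $j$ with $2^{2-j}m\le\delta$.
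Then $2^jr/m<8r/\delta<Y$, and the corresponding points $f(\tau,z)$ lie in
the flow box, hence in $\B$. It follows that $f(\tau,0)\in\B$ for
$|\tau|\le2m$. But by \eqref{rel} the path $f(\tau,0)$,
$\tau\in[0,\omega_\lambda(0)]$, joins two different lifts of $\B$ to
$\widetilde M$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{cont}}
We use Beurling's estimate \cite{GM}. Let $W$ be a simply connected plane
domain, $b\notin W$ and $s\in W$. Then the harmonic measure of
$\{|s'-b|=r\}$ from $s$, in $W\cap\{|s'-b|<r\}$, is at most
$C(|s-b|/r)^{1/2}$. Below, $W$ is any component of $O$, and the constants
do not depend on it.

\smallskip\noindent\emph{Step 1: for $L,R\ge1$,}
\begin{equation}\label{area}
\int_{O\cap\{v<L,\ |t|<R\}}|z'|^2\lesssim LR .
\end{equation}
In the coordinates $(t,z)$, the part of the flow box over this set has
volume $\pi\delta^2$ times the integral. Its images under the deck
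transformations are disjoint, and by \eqref{deck} they have the same
volume. The images with $|k|\le R$ lie in $\{|t|\le CR,\ 1<\Im z<1+L\}$.
Modulo $z\mapsto z+1$ this set has volume $O(LR^2)$, which proves
\eqref{area}.

\smallskip\noindent\emph{Step 2: there is $r_0>0$ such that}
\begin{equation}\label{logb}
v\lesssim\log(2+a)\qquad\text{on }O\cap D_{r_0}.
\end{equation}
Let $s\in W\cap D_{r_0}$, and assume that $V=v(s)$ is large. Let $g$ be a
Riemann map from the unit disc onto $W$ with $g(0)=s$. If $r_0$ is small,
Beurling's estimate shows that $g$ has a limit in $D\setminus O$ along
three quarters of the radii. By the maximal inequality for positive
harmonic functions, $a\circ g\le Ca(s)$ along three quarters of the radii.
So along half of the radii both hold, and there $v\circ g\to0$ by
\eqref{bdry}.

By Lemma~\ref{bloch} and Koebe's theorem, $v\circ g\ge V/2$ on the disc of
radius $1-e^{-cV}$. On each of these radii, $v\circ g$ must therefore fall
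from $V/2$ to $0$ within a length $e^{-cV}$. By the Cauchy--Schwarz
inequality and \eqref{area}, $V^2e^{cV}\lesssim V(1+a(s)^2)$. This proves
\eqref{logb}.

\smallskip\noindent\emph{Step 3: $v$ is bounded on $D_{r_0/10}$.}
For $\kappa>0$ let $v_\kappa=(v-\kappa a)_+$ on $W$, and $v_\kappa=0$
elsewhere. By \eqref{bdry} and \eqref{logb}, $v_\kappa$ is continuous on
$D_{r_0}$, so it is subharmonic there. If $b\notin W$ and the disc of
radius $r$ about $b$ is relatively compact in $D_{r_0}$, we get
\begin{equation}\label{beur}
v_\kappa(s)\le C\,(|s-b|/r)^{1/2}\max_{|s'-b|\le r}v_\kappa(s')
\qquad\text{for }|s-b|<r .
\end{equation}

Let $s\in W\cap D_{r_0/10}$, and suppose that $V=v(s)$ exceeds a large
constant $V_0$. Let $b\in\partial W$ be nearest to $s$, and put
$d=|s-b|\le|s|$. Let $s'$ be the point of $[s,b]$ at distance $d/K$ from
$b$, where $K$ is a large universal constant. By Lemma~\ref{bloch},
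$v(s')\ge V-C\log K\geq3V/4$. By Harnack's inequality,
$a(s')\lesssim a(s)$. Apply \eqref{beur} with $r=d/2$ and
$\kappa=V/(4a(s'))$. We find $s_1\in W$ with $|s_1-b|\le d/2$ and
$v_\kappa(s_1)\ge2V$. Thus
\[
v(s_1)\ge2v(s),\qquad\frac{a(s_1)}{v(s_1)}\le C\,\frac{a(s)}{v(s)},\qquad
\dist(s_1,\partial W)\le\frac d2 .
\]
Repeating this construction gives points $s_j$ within $3d$ of $s$, with
$v(s_j)\ge2^jV$ and $\log(2+a(s_j))=O(\log v(s_j))$. This contradicts
\eqref{logb}. So $v\le V_0$ on $D_{r_0/10}$.

\smallskip
Finally, apply \eqref{beur} with $b=0$ and let $\kappa\to0$. We obtain
$v(s)\lesssim|s|^{1/2}$ near $0$, so $v$ is continuous at $P$. A continuous
nonnegative function that is pluriharmonic where it is positive is
plurisubharmonic.\qed

\section{Precise version of Theorem~\ref{main}}

\begin{theorem}\label{precise}
Let $X$ be a complete holomorphic vector field on $\C^2$ with an isolated
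zero $P_0$. Then $X$ has no other isolated zero, and both eigenvalues at
$P_0$ are nonzero. If $\alpha$ is their quotient, one of the following
holds.

\smallskip\noindent\textbf{A)} $\alpha\notin\R_{<0}$, and $X$ is
holomorphically conjugate on $\C^2$ to a field of the form \emph{2)} or
\emph{3)}.

\smallskip\noindent\textbf{B)} $\alpha\in\Q_{<0}$, and $X$ is in Suzuki's
list.

\smallskip\noindent\textbf{C)} $\alpha\in\R_{<0}\setminus\Q$, and near
$P_0$ the foliation of $X$ is holomorphically equivalent to that of
$x\partial_x+\alpha y\partial_y$.
\end{theorem}

\begin{proof}
The three cases follow from Property~\ref{eig} and
Propositions~\ref{poinc} and \ref{lin}. For C) we use that a saddle with
linearizable holonomy defines a linearizable foliation \cite{MM}.

Suppose there is a second isolated zero $P_0'$. Then $X$ is not in Suzuki's
list, so both zeros are of type C) and \S5 applies to each of them. We mark
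with a prime the objects attached to $P_0'$. Let $Y_0$ be the complement of
$\Sing X$ and of the four separatrices. It is open, connected and
invariant. It contains $S$ and $S'$, because a trajectory in $S$ or $S'$
accumulates on a real hypersurface and so is not contained in a closed
curve. Let $\widetilde Y$ be the part of $\widetilde M'$ lying over $Y_0$.

\smallskip\noindent\emph{Step 1: $S\cap S'=\emptyset$.}
The group $\pi_1(S)=\Z^2$ is generated by loops arbitrarily close to a
compact disc in $C_1$. The functions $x'$ and $y'$ have logarithms near
that disc. So $S$ lifts homeomorphically to $\widetilde Y$. By
\eqref{rigid}, every point of a lift of $S$ is recurrent for the flow. By
Lemma~\ref{inj}, the flow on the preimage of $S'$ is a translation of
$\C\times H$, and has no recurrent point.

\smallskip\noindent\emph{Step 2: an invariant pluriharmonic function.}
By Proposition~\ref{cont}, the set $Y=\{v<1,\ v'<1\}\subset Y_0$ is open.
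Let $\mathcal F$ be the family of flow invariant plurisubharmonic functions
$u$ on $Y$ with $0\le u\le1-v$. It contains $v'$. The upper regularization
$U$ of $\sup\mathcal F$ also belongs to $\mathcal F$. We show that $U$ is
pluriharmonic.

Let $D\Subset D'\Subset Y$ be small transversal discs. Let $U_D$ be the
subharmonic function on $D'$ obtained from $U$ by harmonic replacement on
$D$. Put
\[
\widehat U(P)=\max\Big(U(P),\ \sup\{U_D(\ph_tP):\ph_tP\in D'\}\Big).
\]
Near a given point, choose $t_0$ and $c$ such that $\ph_tP\notin D'$
whenever $|t-t_0|<c$. In the formula, replace $U_D(\ph_tP)$ by
$U_D(\ph_tP)-\kappa\log(|t-t_0|/c)$, with $\kappa>0$. Each term is then
locally a plurisubharmonic function of $P$. It is at most $U(P)$ when
$\ph_tP\notin\overline D$ or when $|t|$ is large. So locally only finitely
many terms matter, and the modified maximum is plurisubharmonic. It
increases to $\widehat U$ as $\kappa\to0$. Hence the regularization
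$\widehat U^*$ is plurisubharmonic, invariant, and at most $1$.

On the collar $\{0<v<1\}$, an invariant plurisubharmonic function is a
subharmonic function of $z$ that is invariant under a dense group of real
translations. It is therefore a convex function of $v$. Where
$v>\max_{\overline D}v$ we have $\widehat U^*=U\le1-v$. By convexity,
$\widehat U^*\le1-v$ everywhere. So $\widehat U^*\in\mathcal F$, which
gives $U_D\le U$. Thus $U$ is harmonic on $D$, as claimed.

The two collars are connected. A path in $Y_0$ from $\{v\ge1\}$ to
$\{v'\ge1\}$ shows that they lie in the same component $Y_1$ of $Y$. Since
$v'\le U\le1-v$, the function $U$ is not constant on $Y_1$. On the first
collar it is therefore a nonzero multiple of $1-v$. So a multiple $\eta$ of
$\partial U$ is a closed holomorphic $1$-form on $Y_1$, with $\eta(X)=0$,
that equals $dz$ on the first collar.

\smallskip\noindent\emph{Step 3: propagation of returns.}
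Join the two collars by a path in $Y_1$ that avoids the zeros of $\eta$.
Cover it by a finite chain of flow boxes, and on each transversal use a
primitive of $\eta$ as coordinate. Take the first box in the first collar.
Take the last one in the second collar, so small that different points of
its transversal have different values of the second coordinate of
$(\Phi')^{-1}$. Lift the chain to $\widetilde Y$.

Fix $\beta=\beta_n$ with $n$ large. Say that a point $s$ of a transversal
\emph{returns} if $\ph_t(s)=s+\beta$ in $\widetilde Y$ for some $t$. The
holonomy preserves $\eta$, so it acts by translations. The returning points
therefore form an open set, on which each time $t$ extends locally as a
holomorphic function. These times are bounded away from $0$. So the maximum
of $-\log|t|$ over them, taken to be $-\infty$ when there is none, is
subharmonic on the transversal or identically $-\infty$. It follows that
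the set of returning points is either empty or dense.

On the first transversal every point returns, by \eqref{deck} and Step 1.
Consecutive boxes overlap, and their coordinates differ by a translation.
Since $\beta$ is small, each transversal in turn has a dense set of
returning points. On the last one, this gives two different points on the
same trajectory in $\widetilde Y$. That contradicts Lemma~\ref{inj} for
$P_0'$.
\end{proof}

\end{document}
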